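\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{step}{Step}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\h}{\mathfrak h}
\newcommand{\Ad}{{\rm Ad}}

\begin{document}

\title{Arithmeticity of non-amenable isometry groups\\ of closed Lorentz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the non-amenable isometry groups of closed smooth Lorentz manifolds, up to compact kernel and commensurability. They are $PSL(2,\R)$ and the arithmetic lattices of $PO(1,d)$ defined by quadratic forms. In particular their groups of components are finitely presented. The proof develops Zeghib's idea that many lightlike geodesic hypersurfaces force a warped product structure.
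\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth Lorentz manifold of dimension $n$, and let $G$ be its isometry group. The possible identity components $G^0$ were classified by Adams and Stuck \cite{AS} and by Zeghib \cite{Z0}, after work of Zimmer \cite{Zi} and Gromov \cite{Gr}. The group $G/G^0$ is less well understood. It can be large: for the flat torus $\R^{1,d}/\Z^{d+1}$ it is $O(1,d;\Z)$.

The strongest general result is due to Frances \cite{F2}. If $G$ has a closed compactly generated subgroup of exponential growth, then $G$ is virtually an extension, with compact kernel, of $PSL(2,\R)$ or of a discrete subgroup of some $PO(1,d)$. As far as we know, it has remained open which Kleinian groups occur in this way, and even whether they are finitely generated. We answer both questions.

\subsection{Large isometry groups are arithmetic}

Let $K\subset\R$ be a totally real number field with ring of integers ${\cal O}_K$. A quadratic form $q$ on $K^{d+1}$ is {\bf admissible} if it is Lorentzian and all its other Galois conjugates $q^\sigma$ are definite. Then $PO(q,{\cal O}_K)$ is a lattice in $PO(1,d)$. The lattices commensurable with these are the arithmetic lattices {\bf of simplest type}.

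\begin{theorem}\label{main}
Suppose that $G$ is not amenable. Then there are $d\geq2$ and a continuous homomorphism $\rho:G\to PO(1,d)$, with compact kernel and closed image, such that one of the following holds.

\medskip\noindent
1) $d=2$, and $\rho(G)$ contains $PSL(2,\R)$.

\medskip\noindent
2) $\rho(G)$ is commensurable with $PO(q,{\cal O}_K)$ for an admissible form $q$, and
$$(d+1)\,[K:\Q]\leq n.$$
Conversely, every admissible form occurs for a flat torus of dimension $(d+1)[K:\Q]$.
\end{theorem}

Thus a non-elementary Kleinian group of infinite covolume never occurs. Finite presentability of lattices and Mostow--Prasad rigidity also give:

\begin{corollary}
If $G$ is not amenable, then $G/G^0$ is finitely presented. A non-arithmetic lattice of $PO(1,m)$, $m\geq3$, is never isomorphic to the group of components of the isometry group of a closed Lorentz manifold.
\end{corollary}

\subsection{The underlying geometry}

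The first half of the proof establishes the following statement.

\begin{theorem}\label{warped}
Suppose that $G$ is not amenable. Then the universal cover $\tilde M$ is a warped product $L\times_w\tilde N$. Here $L$ is a complete Riemannian manifold, and $\tilde N$ is either a Minkowski space of dimension $d+1\geq3$ or the anti de Sitter space $\widetilde{SL(2,\R)}$. The lifts of the elements of $G$ preserve the two factor foliations.
\end{theorem}

\paragraph{Earlier work.} For analytic metrics, this warped product is due to Zeghib \cite{Z1,Z2}. For smooth metrics, Frances \cite{F2} obtains local Killing fields on an open dense set. The case where $M$ has a somewhere timelike Killing field was studied by Piccione and Zeghib \cite{PZ}, and dimension three by Frances \cite{F1}. We do not treat amenable $G$, for which we refer to \cite{F2}.

\paragraph{The method.} Divergent sequences in $G$ produce lightlike geodesic foliations \cite{Z1}. The central idea of \cite{Z2} is that, when there are many lightlike geodesic hypersurfaces, the span $E$ of their normals is umbilical and $E^\perp$ is geodesic. The resulting Killing fields are then spread over the manifold by analyticity.

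We apply this idea to the limit foliations alone. Invariance of volume gives a relation between the transverse derivatives of any three of them (\S\ref{limit}). This relation yields the warped product on an open set, and also a frame of $E$ in which all limit directions are constant (\S\ref{local}). A conjugate point argument replaces analytic continuation (\S\ref{global}). Finally, we identify a large part of $G$ with the integer points of an algebraic group (\S\ref{flat}).

\paragraph{Flat tori.} The following familiar construction gives the converse in Theorem \ref{main}. Let $q$ be admissible, and write $K^{d+1}\otimes_\Q\R=\bigoplus_\sigma\R^{d+1}$. Equip this space with the Lorentz form $q+\sum_{\sigma\neq id}t_\sigma q^\sigma$. We choose the $t_\sigma$ so that each $t_\sigma q^\sigma$ is positive, and so that $1$ and the $t_\sigma$ are linearly independent over $\overline\Q$.

A linear isometry preserving the lattice ${\cal O}_K^{d+1}$ then preserves each $q^\sigma$ separately. So it preserves each summand, and is $K$-linear. The isometry group of the quotient torus is therefore the semi-direct product of $O(q,{\cal O}_K)$ with the translations.

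\paragraph{An incomplete example.} Let $K$ be quadratic, $q^\sigma$ positive, and $\varepsilon>1$ a unit of norm one. On $\R\times\R^{d+1}\times\R^{d+1}$ consider
$$dt^2+\varepsilon^{-2t}q(dx)+\varepsilon^{2t}q^\sigma(dx').$$
Divide by the translations in ${\cal O}_K^{d+1}$ and by $(t,x,x')\mapsto(t+1,\varepsilon x,\varepsilon^{-1}x')$. This is a Lorentzian variant of a construction in \cite{MN}. The quotient is closed and analytic, and $O(q,{\cal O}_K)$ acts on it isometrically.

The warping function is not invariant under the fundamental group. The slices $x'=$ constant are totally geodesic Poincar\'e patches of anti de Sitter space, so the metric is incomplete. Hence the completeness assertion in Theorem 1.2 of the arXiv version of \cite{Z2} needs an additional hypothesis. We do not use that theorem.

\section{Limit foliations}\label{limit}

From now on, $G$ is not amenable. It is a Lie group, it acts freely and properly on the bundle of orthonormal frames, and it preserves the finite volume of $M$. Fix a timelike line field $\bf t$. Changing the sign of the metric $g=\langle\,,\rangle$ along $\bf t$ gives an auxiliary Riemannian metric, with which we measure distances and norms. Orthogonality refers to $g$.

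For $f\in G$, the singular values of $D_xf$ are $\lambda,1,\ldots,1,\lambda^{-1}$. By properness, $\min_x\lambda\to\infty$ as $f\to\infty$. When $\lambda>1$, the most contracted direction is a null line $k_f(x)$. We have $k_f^\perp=k_f\oplus\Sigma_f$, where $\Sigma_f$ is the singular space for the value $1$. Both $\Sigma_f$ and its image are orthogonal to $\bf t$.

The next fact is from \cite{Z1}. We recall the argument, since we need its uniformity.

\begin{fact}\label{compact}
If $f_j\to\infty$, a subsequence of $k_{f_j}$ converges uniformly to a null line field $\ell_F$, which is the normal of a foliation $F$ by lightlike geodesic hypersurfaces. The Lipschitz constant of $\ell_F$ is bounded in terms of $M$.
\end{fact}

\begin{proof}
Let $S_x$ be the image under $\exp_x$ of a ball of fixed small radius in $k_f(x)^\perp$. Since $f\circ\exp_x=\exp_{fx}\circ D_xf$, the derivative of $f$ is uniformly bounded on $TS_x$. So $S_x$ is tangent to $k_f^\perp$ up to an error $C\delta$, where $\delta=1/\min\lambda$.

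Let $\theta$ be the angle, in a chart, between $k_f^\perp$ at two nearby points $x,y$. The hypersurfaces $S_x$ and $S_y$ belong to a smooth compact family independent of $f$. Hence, if $\theta$ exceeds a suitable multiple of ${\rm dist}(x,y)$, they meet at an angle at least $\theta/2$. It follows that $\theta\leq C'({\rm dist}(x,y)+\delta)$.

The Arzel\`a--Ascoli argument now gives a Lipschitz limit $\ell$. For every $x$, the hypersurface $\exp_x(\ell(x)^\perp)$ is tangent to $\ell^\perp$ near $x$. So $\ell^\perp$ is integrable, with geodesic leaves.
\end{proof}

Let $\Lambda$ be the set of these {\bf limit foliations}. It is nonempty, $G$-invariant, and compact for uniform convergence. The singular value decomposition gives the following property.

\begin{quote}
(NS) Suppose that $k_{f_j}\to\ell_{F^-}$ and $k_{f_j^{-1}}\to\ell_{F^+}$. Then $Df_j$ sends the null lines at a given positive distance from $\ell_{F^-}$ uniformly close to $\ell_{F^+}$.
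\end{quote}

\paragraph{Consequences of non-amenability.} The first one is a case of Zimmer's theory of amenable actions \cite[Ch.~4]{Zb}.

\begin{fact}\label{noinv}
Let $G'\subset G$ be open and of finite index. No $G'$-invariant set of positive volume carries an invariant measurable field of timelike lines, or of nonempty finite sets of null lines. (Invariance is meant almost everywhere, for each element of $G'$.)
\end{fact}

\begin{proof}
A finite set of at least three null lines determines a timelike line. So we would get, over an invariant set $Y$ of positive volume, a reduction of the frame bundle to the stabilizer $Q$ of a timelike line, a null line, or a pair of null lines. This group is amenable.

Take a measurable section $\sigma$ of the reduction, and write $Df\,\sigma(x)=\sigma(fx)c(f,x)$. Take probability measures $\nu_i$ on $Q$ with $\|a\nu_i-\nu_i\|\to0$ for all $a\in Q$. As $G'$ acts freely and properly on frames, there is an equivariant Borel map $\Psi$ from the frame bundle to $G'$. Let $\mu_i$ be the image of ${\rm vol}|_Y\otimes\nu_i$ under $(x,a)\mapsto\Psi(\sigma(x)a)$. Then
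$$\|f\mu_i-\mu_i\|\leq\int_Y\|c(f,x)\nu_i-\nu_i\|\,dx\longrightarrow0$$
for each $f\in G'$. So $G'$ is amenable, a contradiction.
\end{proof}

\begin{fact}\label{minimal}
Every $G$-orbit in $\Lambda$ is dense.
\end{fact}

\begin{proof}
Consider the square integrable functions on the bundle of null lines, for volume on the base and counting measure on the fibres. Let $1_F$ be the indicator of the graph of $\ell_F$, and let $\cal H$ be the closed span of the $1_F$. The scalar product of $1_F$ and $1_{F'}$ is ${\rm vol}\{\ell_F=\ell_{F'}\}$.

The group $G$ acts unitarily on $\cal H$. It has no nonzero invariant vector, since the fibrewise maxima of the modulus of such a vector would contradict Fact \ref{noinv}. The vector of least norm in the closed convex hull of $G\cdot1_F$ is therefore $0$. Hence
$$\inf_{f\in G}{\rm vol}\{\ell_{fF}=\ell_{F'}\}=0\qquad\mbox{for all }F,F'\in\Lambda.$$

Given $F,F^+\in\Lambda$, choose $f_j$ and $F^-$ as in (NS). Choose $f$ with ${\rm vol}\{\ell_{fF}=\ell_{F^-}\}<\epsilon$. For large $j$, the foliation $f_jfF$ is arbitrarily close to $F^+$ outside a set of volume $2\epsilon$. Thus $F^+$ is a limit in measure of elements of $G\cdot F$. The common Lipschitz bound makes the convergence uniform.
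\end{proof}

\paragraph{The transverse derivative.} The line field $\ell_F$ is differentiable almost everywhere, and parallel along the leaves of $F$. So there is a measurable section $\tau_F$ of $\ell_F^\perp/\ell_F$ such that
\begin{equation}\label{tau}
\nabla_X\ell\equiv\langle X,\ell\rangle\,\tau_F \pmod{\ell_F}
\end{equation}
for every local Lipschitz section $\ell$ of $\ell_F$. The metric $g$ is positive definite on $\ell_F^\perp/\ell_F$, and $\tau_F$ is bounded independently of $F$. Let $\hat\tau_F$ be the representative of $\tau_F$ orthogonal to $\bf t$. Its auxiliary norm is the $g$-norm of $\tau_F$. Thus $\|\hat\tau_F\|_{L^2}$ is constant on $G$-orbits.

\begin{fact}\label{strong}
The map $F\mapsto\hat\tau_F$ is continuous from $\Lambda$ to $L^2$.
\end{fact}

\begin{proof}
It is weakly continuous, because derivatives of uniformly convergent, uniformly Lipschitz fields converge weakly. So the norm is lower semicontinuous. It is constant on orbits, hence constant by Fact \ref{minimal}. Weak convergence together with convergence of norms is strong convergence.
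\end{proof}

Let $\ell,k$ be distinct null lines at a point. A class in $\ell^\perp/\ell$ has a unique representative orthogonal to $k$. We call the class of this representative in $k^\perp/k$ its {\bf transfer} to $k$.

\begin{proposition}\label{triple}
Let $F_0,F_1,F_2\in\Lambda$. At almost every point where $\ell_{F_1}$ and $\ell_{F_2}$ both differ from $\ell_{F_0}$, the transfers of $\tau_{F_1}$ and $\tau_{F_2}$ to $\ell_{F_0}$ are equal.
\end{proposition}

\begin{proof}
Let $Y$ be a compact set of points where both lines differ from $\ell_{F_0}$. Take $f_j\to\infty$ with $k_{f_j}\to\ell_{F_0}$. After extraction, $k_{f_j^{-1}}$ converges and $f_jF_i\to F_i'$ for $i=1,2$.

By (NS), the distance between $\ell_{F_1'}$ and $\ell_{F_2'}$ tends to $0$ uniformly on $f_j(Y)$. On the set where these Lipschitz fields coincide, $\hat\tau_{F_1'}=\hat\tau_{F_2'}$ almost everywhere. Hence $\int_{f_j(Y)}|\hat\tau_{F_1'}-\hat\tau_{F_2'}|^2\to0$. By Fact \ref{strong} and invariance of volume,
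\begin{equation}\label{small}
\int_Y|\hat\tau_{f_jF_1}-\hat\tau_{f_jF_2}|^2(f_jx)\,dx\longrightarrow0.
\end{equation}

At $x\in Y$, let $t_i$ be the representative of $\tau_{F_i}$ orthogonal to $k_{f_j}$, and let $s_i$ be its component in $\Sigma_{f_j}$. These vectors are uniformly bounded for large $j$. The map $Df_j$ contracts $t_i-s_i$, and sends $s_i$ to a vector orthogonal to $\bf t$. Therefore $\hat\tau_{f_jF_i}(f_jx)=Df_j\,s_i+o(1)$.

As $Df_j$ is isometric on $\Sigma_{f_j}$, the integrand of (\ref{small}) is $|s_1-s_2|^2+o(1)$. This converges to the squared distance between the two transfers.
\end{proof}

\section{Many limit foliations give Killing fields}\label{local}

Let $E_x$ be the span of the lines $\ell_F(x)$, $F\in\Lambda$, and let $d+1$ be the maximum of $\dim E_x$. Fact \ref{noinv} gives $d\geq2$. The set where the maximum is attained is open and invariant, and over it $E$ is a Lipschitz bundle of Lorentzian subspaces. Let $U$ be a connected component of this set. Since the volume is finite, the stabilizer $G_U$ of $U$ has finite index in $G$.

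Put $N=\R^{1,d}$, with its form $q$. In an oriented Lorentz space of dimension $3$, the cross product is defined by $\langle X\times Y,Z\rangle=\det(X,Y,Z)$.

\begin{theorem}\label{killing}
Over $U$ there is a smooth field of linear isometries $I_x:N\to E_x$, defined up to sign, with the following properties.

i) For each $F\in\Lambda$ there is a null line $\xi_F\subset N$ such that $\ell_F=I(\xi_F)$ on $U$.

ii) Locally there is a positive function $w$, constant along $E$ and unique up to a constant factor, such that $V_v=wI(v)$ is a Killing field for all $v\in N$.

iii) Either the $V_v$ commute, or $d=2$ and $[V_v,V_{v'}]=cV_{v\times v'}$ for a constant $c\neq0$.

iv) There is a homomorphism $\rho:G_U\to PO(1,d)$ such that $D_xf\circ I_x=\pm I_{fx}\circ\rho(f)$.
\end{theorem}

The proof takes three steps. The first corresponds to the study of Weingarten endomorphisms in \cite{Z2}.

\begin{step}The form of the transverse derivatives.\end{step}

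Fix a countable dense subset $\Lambda_0\subset\Lambda$. Work at a point of $U$ where Proposition \ref{triple} holds for all triples in $\Lambda_0$. Then $\tau_F$ depends only on the line $\ell_F$ at this point.

Three distinct lines $\ell_1,\ell_2,\ell_3$ of our family span a Lorentzian $3$-space $W$, which we orient. For a null vector $\ell\in W$, define $J(\ell)\in(\ell^\perp\cap W)/\R\ell$ by
$$X\times\ell\equiv\langle X,\ell\rangle J(\ell)\qquad(X\in W).$$
For another null vector $k\in W$, the representative of $J(\ell)$ orthogonal to $k$ is $k\times\ell/\langle k,\ell\rangle$. So the transfer of $J(\ell)$ to $k$ is $-J(k)$. Decomposing along $W^\perp$ and $W$, we deduce from Proposition \ref{triple} that
$$\tau_i=\eta_W+\kappa_WJ(\ell_i),\qquad\eta_W\in W^\perp,\qquad i=1,2,3.$$

Now keep $\ell_1,\ell_2$ fixed and vary $\ell_3$. Let $t_1,t_2$ be the representatives of $\tau_1,\tau_2$ in $(\ell_1\oplus\ell_2)^\perp$. Then
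$$\frac{t_1+t_2}2=\eta_W,\qquad\frac{t_1-t_2}2=\kappa_W\frac{\ell_2\times\ell_1}{\langle\ell_1,\ell_2\rangle}.$$
The first vector is orthogonal to every $W$, hence to $E$. The second lies in every $W$ and is orthogonal to $\ell_1\oplus\ell_2$, so it vanishes if $d\geq3$. We obtain a section $\eta$ of $E^\perp$ and a function $\kappa$ such that, almost everywhere,
\begin{equation}\label{form}
\tau_F=\eta+\kappa J(\ell_F)\qquad(F\in\Lambda_0).
\end{equation}
Both are measurable and locally bounded. If $d\geq3$, all terms containing $\kappa$ are to be omitted.

\begin{step}The frame $I$.\end{step}

For a section $Y$ of $E$, put
$$\nabla'_XY=\nabla_XY-\langle X,Y\rangle\eta-\kappa X^E\times Y,$$
where $X^E$ is the projection of $X$ to $E$. By (\ref{tau}) and (\ref{form}), $\nabla'$ preserves each $\ell_F$, $F\in\Lambda_0$. So it is a connection on $E$, and it is metric.

Locally choose $d+1$ independent fields among these lines. Choose Lipschitz sections $\ell_0,\ldots,\ell_d$ of them with $\langle\ell_0,\ell_i\rangle=-1$ for $i\geq1$, and $\langle\ell_1,\ell_2\rangle=-1$. Write $\nabla'\ell_i=a_i\ell_i$. The normalization gives $a_0+a_i=0=a_1+a_2$, so all the $a_i$ vanish. We get a Lipschitz field of isometries $I:N\to E$ such that
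\begin{equation}\label{frame}
\nabla_X(Iv)=\langle X,Iv\rangle\eta+\kappa X^E\times Iv
\end{equation}
almost everywhere. In this frame every $\ell_F$ is constant, first for $F\in\Lambda_0$ and then for all $F$ by density.

An isometry of $N$ fixing each line of a spanning set of null lines is $\pm1$, because its eigenvalues on any two of these lines have product $1$. So the local frames glue, up to sign, over $U$. This proves (i). Since $G$ preserves $\Lambda$, the same uniqueness shows that $I_{fx}^{-1}\circ D_xf\circ I_x$ is locally constant for $f\in G_U$. This proves (iv).

\begin{step}The Killing fields.\end{step}

Let $(e_i)$ be an orthonormal basis of $N$. Let $\theta_i$ be the forms dual to the $Ie_i$ and vanishing on $E^\perp$, and put $\beta=\langle\eta,\cdot\rangle$. From (\ref{frame}),
\begin{equation}\label{structure}
d\theta_i=\theta_i\wedge\beta+2\epsilon_i\kappa\,\theta_j\wedge\theta_k,\qquad[Iv,Iv']=2\kappa\,Iv\times Iv'.
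\end{equation}
Here, for $d=2$, the triple $(i,j,k)$ is cyclic and the $\epsilon_i$ are fixed signs.

We differentiate once more, in the sense of distributions. This is legitimate, since first derivatives of bounded functions can be multiplied by Lipschitz functions, with the usual product rule. The result is
$$\theta_i\wedge d\beta=2\epsilon_i(d\kappa-\kappa\beta)\wedge\theta_j\wedge\theta_k.$$
If $d\geq3$ this gives $d\beta=0$. If $d=2$ it gives $\theta_i\wedge\theta_j\wedge d\beta=0$ for all $i,j$, so $d\beta$ is a combination of the $\theta_j\wedge\theta_k$. But $d\beta(Iv,Iv')=-\beta([Iv,Iv'])=0$. So again $d\beta=0$, and then $d\kappa=\kappa\beta$.

Write locally $\beta=-d\log w$. The function $w$ is Lipschitz and constant along $E$, and $\kappa w$ is constant. By (\ref{frame}), the covariant derivative of $V_v=wIv$ is skew-symmetric. So $V_v$ is a weak solution of the Killing equation.

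The usual identity expressing $\nabla^2V_v$ linearly in terms of $V_v$ and the curvature then holds in the sense of distributions, and shows that $V_v$ is smooth. Hence $w$ and $I$ are smooth. Two Killing fields which are proportional differ by a constant factor, whence the uniqueness in (ii). Finally, (\ref{structure}) gives (iii), with $c=2\kappa w$.\hfill$\Box$

\section{From an open set to the whole manifold. Proof of Theorem \ref{warped}}\label{global}

\begin{proposition}\label{all}
We have $U=M$.
\end{proposition}

Suppose not. The $1$-jet of a Killing field satisfies, along any path, a linear differential equation whose coefficients are smooth on all of $M$. Consider a smooth path which lies in $U$ except for its endpoint $x\in\partial U$. Along it the $1$-jet of $V_v$ has a limit at $x$, which is nonzero for $v\neq0$.

\begin{fact}\label{boundary}
The limit map $v\mapsto V_v(x)$ has rank one, and its kernel is $s^\perp$ for a timelike line $s\subset N$. All limit foliations are tangent at $x$.
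\end{fact}

\begin{proof}
We first adapt the fact, used in \cite{Z2}, that lightlike Killing fields have no zeros. Let $v\neq0$ be null. Differentiating $\langle V_v,V_v\rangle=0$ twice on $U$, we see that $\langle\nabla_XV_v,\nabla_XV_v\rangle$ is a curvature term quadratic in $V_v$. This identity passes to the limit. If $V_v(x)=0$, the skew-symmetric endomorphism $\nabla V_v(x)$ thus has totally isotropic image. Its rank is even and at most one, so it is zero. This is impossible, and therefore $V_v(x)\neq0$.

By continuity, $\ell_F(x)$ is spanned by $V_v(x)$ for $0\neq v\in\xi_F$. Moreover $\langle V_v(x),V_{v'}(x)\rangle=a\,q(v,v')$, where $a=\lim w^2$. If $a\neq0$, then $\dim E_x=d+1$ and $x\in U$, which is false. So the image is totally isotropic, hence a line. The kernel is a hyperplane without null vectors, hence spacelike.
\end{proof}

\paragraph{The set $U$ is saturated.} Let $Z$ be the closed set where all limit foliations are tangent. Two geodesic hypersurfaces tangent at a point coincide near it, so $Z$ is a union of common leaves. The endpoints considered above are dense in $\partial U$, as one sees by joining points of $U$ to a nearest point of $\partial U$. Thus $\partial U\subset Z$. It follows that $U$ is a component of $M-Z$, and is a union of leaves of any $F\in\Lambda$.

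\paragraph{There are no thin gaps.} Fix $F\in\Lambda$. Around a point of $\partial U$ take a foliation chart $(-1,1)\times D$ for $F$, where $D$ is a disc. We choose the vertical segments to be orbits of a smooth transverse vector field, the central one being a geodesic without conjugate points. In this chart $U$ is ${\cal J}\times D$, for an open set ${\cal J}\subset(-1,1)$.

Suppose that a component of $\cal J$ has both ends in $(-1,1)$. It gives a geodesic segment in $U$ with both endpoints on $\partial U$. Let $s,s'$ be the two lines given by Fact \ref{boundary}. As $\dim N\geq3$, there is $v\neq0$ in $s^\perp\cap s'^\perp$. Then $V_v$ is a nonzero Jacobi field along the segment, and it vanishes at both ends. This contradicts the choice of the chart. So $U$ meets the chart in at most two slabs.

\paragraph{End of the proof of Proposition \ref{all}.} On each slab, the $V_v$ extend continuously to the boundary plaque, by solving the jet equation along the vertical segments. So $s$ is a continuous function on that plaque. Finitely many slightly smaller charts cover $\partial U$.

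Consequently, the lines $s$ obtained from all paths ending on $\partial U$ form a nonempty bounded subset of the hyperbolic space of $N$. This subset is invariant under $\rho(G_U)$, which therefore fixes its circumcentre. The image of the circumcentre by $I$ is a $G_U$-invariant timelike line field on $U$. This contradicts Fact \ref{noinv}.\hfill$\Box$

\paragraph{The homomorphism $\rho$.} It is now defined on $G$. Let $e_0\in N$ be a unit timelike vector, and let $g'$ be the Riemannian metric obtained from $g$ by changing the sign along $Ie_0$. For this metric $\|D_xf\|=\|\rho(f)\|$. So $\rho$ is proper: its kernel is compact and its image is closed.

\begin{fact}\label{dense}
The Zariski closure of $\rho(G)$ contains $SO^0(1,d)$.
\end{fact}

\begin{proof}
The identity component of this closure is not amenable. A connected non-amenable subgroup of $SO^0(1,d)$ is the product of $SO^0(N')$, for a Lorentzian subspace $N'\subset N$, with a group of rotations of $N'^\perp$ \cite[\S4.4]{CG}. The group $\rho(G)$ preserves $N'$. So the derivatives of the elements of $G$ are uniformly bounded on $I(N'^\perp)$. It follows that $I(N'^\perp)\subset\ell_F^\perp$ for every $F\in\Lambda$, and hence that $N'=N$.
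\end{proof}

\paragraph{The non-commutative case.} If $c\neq0$, there is a unique scaling of the family $(V_v)$ for which $c=1$. These Killing fields are then defined on all of $M$, and form a copy of $\mathfrak{sl}(2,\R)$. On their flows, $\rho$ is the adjoint representation. This is case (1) of Theorem \ref{main}.

\paragraph{The global product.} In both cases the $V_v$ are defined on $\tilde M$, and they are complete. For $c\neq0$ they come from $M$. For $c=0$ they commute with $Ie_0$, so they are Killing fields of the complete metric $g'$.

Let $\tilde N$ be the simply connected group whose Lie algebra is spanned by the $V_v$. It acts on $\tilde M$. By (\ref{structure}), the forms $\theta_i/w$, which are dual to the $V_{e_i}$, satisfy the Maurer--Cartan equations of $\tilde N$. They integrate to an equivariant map $\tilde M\to\tilde N$, whose fibres are tangent to $E^\perp$.

Hence $\tilde M=L\times\tilde N$, where $L$ is a fibre. Since the $V_v$ are Killing fields, $g=g_L\oplus w^2q$, where $q$ now denotes the bi-invariant metric of $\tilde N$. The fibre $L$ is closed in $(\tilde M,g')$, so it is complete. This proves Theorem \ref{warped}.

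\section{The flat case. Proof of Theorem \ref{main}}\label{flat}

It remains to treat $c=0$. Then $\tilde M=L\times_wN$, and we regard $N$ as a group of translations of $\tilde M$. Let $\Gamma=\pi_1(M)$, and let $\tilde G$ be the group of lifts of elements of $G$.

Let $A$ be the closed group of isometries $u$ of $L$ for which $r(u)=w/(w\circ u)$ is constant. It acts isometrically on $\tilde M$ by $(y,v)\mapsto(uy,r(u)v)$. So we have a group of isometries
$$S=(A\times O(1,d))\ltimes N.$$
By Theorem \ref{killing}, every element of $\tilde G$ normalizes $N$ and acts affinely on the second factor. Thus $\tilde G$ is the normalizer of $\Gamma$ in $S$, and $\rho$ is induced by the projection $S\to PO(1,d)$.

The group $\Gamma$ lies in $S_1=(A\times\{\pm1\})\ltimes N$. As $S_1$ preserves $g'$, it acts properly on $\tilde M$. So $\Gamma$ is a cocompact lattice in $S_1$.

\subsection{A rational structure}

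Let $\overline\Gamma$ be the closure of $\Gamma N$, let $H$ be its identity component, and put $\Gamma_0=\Gamma\cap H$. Then $\overline\Gamma=\Gamma H$, the group $\Gamma_0N$ is dense in $H$, and $\Gamma_0$ is a cocompact lattice in $H$. Write $H=P\ltimes N$, with $P\subset A$ connected.

Analogues of the next fact are known for Riemannian flows \cite{Ca} and for similarity structures \cite{Ko}.

\begin{fact}\label{abelian}
The group $H$ is abelian, and $r=1$ on $P$.
\end{fact}

\begin{proof}
Extend $r$ to the character by which $H$ acts on $N$. If $\gamma\in\Gamma_0$ and $r(\gamma)=1$, then $\gamma$ commutes with $N$. The map $h\mapsto h\gamma h^{-1}$ then sends the dense set $\Gamma_0N$ into the discrete set $\Gamma_0$. As $H$ is connected, $\gamma$ is central in $H$.

This applies to the commutators of $\Gamma_0$. So $\Gamma_0$ is nilpotent, and hence so is $P$. The modular function of $H$ is therefore $r^{\pm(d+1)}$. Since $H$ has a lattice, $r=1$. Now $\Gamma_0$ and $N$ are both central in $H$.
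\end{proof}

Let $\h=N\oplus\mathfrak p$ be the Lie algebra of $H$. It contains the lattice $\h_\Z=\exp^{-1}(\Gamma_0)$. Since $N$ is dense in the torus $H/\Gamma_0$, it lies in no proper rational subspace of $\h$.

The group $\tilde G$ normalizes $H$ and preserves $\h_\Z$. Its action on $N\subset\h$ determines $\rho$. So $\rho(G)$ is countable and closed, hence {\bf discrete}.

\subsection{Construction of isometries}

We must show that $\rho(G)$ is large. We first place a large part of $\tilde G$ in a connected group which is semisimple modulo $H$.

The normalizer of $\overline\Gamma$ in $S$ contains $\tilde G$, $N$ and $O(1,d)$. So it is $(A_1\times O(1,d))\ltimes N$ for a closed subgroup $A_1\subset A$. Let $B_1$ be its identity component. The projection of $\overline\Gamma$ to $A$ is closed and cocompact, is normal in $A_1$, and has identity component $P$.

Two things follow. First, $B_1\Gamma$ has finite index in this normalizer, so $\rho(\tilde G\cap B_1)$ has finite index in $\rho(G)$. Second, $A_1^0/P$ covers a compact connected Lie group, so its commutator subgroup $A_2/P$ is compact, connected and semisimple. Put
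$$B=(A_2\times SO^0(1,d))\ltimes N.$$
This connected group contains $[B_1,B_1]$. By Fact \ref{dense}, $\rho(\tilde G\cap B)$ is Zariski dense in $SO^0(1,d)$. We have $B/H=(A_2/P)\times SO^0(1,d)$. This group acts on $N\subset\h$ through the standard representation of the second factor, and on $\mathfrak p$ through the compact first factor.

\begin{proposition}\label{lattice}
The group $\Delta=\Ad(\tilde G\cap B)\subset GL(\h_\Z)$ restricts on $N$ to a lattice of $SO^0(1,d)$.
\end{proposition}

\begin{proof}
Being connected, $B$ acts trivially on the discrete group $\overline\Gamma/H$. So
$$z_b(\gamma)=b\gamma b^{-1}\gamma^{-1}\in H\qquad(b\in B,\ \gamma\in\Gamma).$$
In particular the actions of $B$ and $\Gamma$ on $\h$ commute. On the universal cover $\tilde B$, lift $z_b(\gamma)$ continuously to $\h$, with $z_1=0$. The commutator identities become
$$z_b(\gamma\gamma')=z_b(\gamma)+\Ad(\gamma)z_b(\gamma'),\qquad z_{bb'}=z_b+\Ad(b)z_{b'}.$$
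Thus $z_b$ belongs to the space of cocycles $W=Z^1(\Gamma,\h)$. As $\Gamma$ is finitely generated, $W$ has finite dimension, and $W_\Z=Z^1(\Gamma,\h_\Z)$ is a lattice in it. Define a representation $\Phi$ of $\tilde B$ on $\h\oplus W\oplus\R$ by
$$\Phi(b)(X,z,t)=(\Ad(b)X,\ \Ad(b)z+tz_b,\ t).$$

If $b$ normalizes $\Gamma$, then it preserves $\h_\Z$ and $z_b\in W_\Z$. Conversely, if $z_b$ and $z_{b^{-1}}$ lie in $W_\Z$, then $b$ normalizes $\Gamma$. Therefore {\it the image of $b$ in $B$ belongs to $\tilde G$ if and only if $\Phi(b)$ is an automorphism of the lattice $\h_\Z\oplus W_\Z\oplus\Z$.}

The Lie algebra of $\Phi(\tilde B)$ is the sum of a semisimple subalgebra and of the image of $\h$, which is an ideal of nilpotent matrices. So it is algebraic, and $\Phi(\tilde B)$ is the identity component of a real algebraic group.

Let $\Delta_1$ be the group of lattice automorphisms in $\Phi(\tilde B)$, and $\bf D$ its Zariski closure. Then $\bf D$ is defined over $\Q$, and $\Phi(\tilde B)$ contains a subgroup of finite index of ${\bf D}(\R)$. Hence $\Delta_1$ has finite index in ${\bf D}(\Z)$.

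Restriction to $\h$ is a $\Q$-morphism from $\bf D$ onto the Zariski closure ${\bf D}'$ of $\Delta$, and it maps $\Delta_1$ onto $\Delta$. A surjective $\Q$-morphism sends arithmetic subgroups to arithmetic subgroups \cite[\S8]{Bo}. So $\Delta$ is arithmetic in ${\bf D}'$.

The group ${\bf D}'(\R)^0$ lies in $\Ad(B)$. By Zariski density it maps onto $SO^0(1,d)$, and the kernel is compact. So the identity component of ${\bf D}'$ has no nontrivial character over $\Q$. By the theorem of Borel and Harish-Chandra \cite{BH}, $\Delta$ is a lattice in ${\bf D}'(\R)$. Its image in $SO^0(1,d)$ is then a lattice.
\end{proof}

The discrete group $\rho(G)$ contains this lattice, so it contains it with finite index.

\subsection{The quadratic form}

The $\Delta$-module $\h=N\oplus\mathfrak p$ is semisimple. The summand $N$ is absolutely irreducible and the action on it is unbounded, while the action on $\mathfrak p$ is bounded. So $N$ occurs with multiplicity one. It lies in the real span of one irreducible summand of $\h_\Q$, and therefore $\h_\Q$ is irreducible.

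The division algebra $K={\rm End}_\Delta(\h_\Q)$ acts on $N$ by real scalars. So it is a number field, embedded in $\R$. By Wedderburn's theorem, the $\Q$-span of $\Delta$ is ${\rm End}_K(\h_\Q)$. The modules
$$\h^\sigma=\h_\Q\otimes_{K,\sigma}{\bf C}\qquad(\sigma:K\to{\bf C})$$
are therefore irreducible, and their sum is $\h\otimes{\bf C}$. The one given by the identity embedding is $N\otimes{\bf C}$, and the others lie in $\mathfrak p\otimes{\bf C}$. In particular $\dim_K\h_\Q=d+1$.

The invariant quadratic form on $N$ is unique up to a scalar. After scaling, $q$ is thus defined on the $K$-space $\h_\Q$.

Let $\sigma\neq id$. The action of $\Delta$ on $\h^\sigma$ is bounded and preserves $q^\sigma$, so its traces are real. The $K$-traces of the elements of $\Delta$ span $K$ over $\Q$, so $\sigma$ is real. A bounded real representation preserves a definite form, and by uniqueness $q^\sigma$ is definite. Hence $q$ is admissible.

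The group $\Delta$ preserves the ${\cal O}_K$-lattice generated by $\h_\Z$. So a subgroup of finite index of $\Delta$ lies in the discrete group $O(q,{\cal O}_K)$. Since $\Delta$ is a lattice, $\rho(G)$ is commensurable with $PO(q,{\cal O}_K)$.

Finally, the abelian group $H$ acts faithfully and properly on the connected manifold $\tilde M$. Its principal isotropy group is therefore trivial, and
$$n\geq\dim H=(d+1)[K:\Q].$$
This is case (2), and Theorem \ref{main} is proved.\hfill$\Box$

\end{document}
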